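\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\Ld}{L_{\Delta}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hQ}{\widehat{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\title[The obstacle problem for the logarithmic Laplacian]{Optimal regularity and structure of the free boundary in the obstacle problem for the logarithmic Laplacian}
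\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a regularity theory for the obstacle problem for the logarithmic Laplacian. Solutions are $C^1$, their gradients have the optimal modulus of continuity $|\log r|^{-1/2}$, and the free boundary is $C^\infty$ near its regular points. For analytic data we show, in every dimension, that at each free boundary point the solution separates from the obstacle like the positive part of a homogeneous polynomial. We also prove that the whole free boundary is then rectifiable and has locally finite $(n-1)$-dimensional measure.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this article is the obstacle problem for the logarithmic Laplacian
\begin{equation}\label{E1.1}
\Ld u(x)=c_n\int_{\Rn}\frac{u(x)\mathbf 1_{B_1}(z)-u(x+z)}{|z|^n}\dd z+\rho_n u(x),
\end{equation}
where $n\geq1$ and
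$$c_n=\pi^{-\frac n2}\Gamma(\tfrac n2),\qquad \rho_n=2\log2+\psi(\tfrac n2)+\psi(1),\qquad \psi=\Gamma'/\Gamma .$$
This operator has symbol $2\log|\xi|$ and is the derivative of $(-\Delta)^s$ at $s=0$, see \cite{CW19}.

For an open set $\Omega\subset\Rn$ and $f,\varphi\in C^\infty(\Omega)$, the problem reads
\begin{equation}\label{E1.2}
\min\{\Ld u-f,\ u-\varphi\}=0\quad\text{in }\Omega .
\end{equation}
Let $L^1_0$ be the space of functions with $\norm{u}_{L^1_0}=\int_{\Rn}|u|(1+|z|)^{-n}\dd z<\infty$. By a solution of \eqref{E1.2} we mean a function $u\in L^1_0\cap C(\Omega)$ such that $u\geq\varphi$ in $\Omega$ and, in the sense of distributions,
$$\Ld u\geq f\quad\text{in }\Omega,\qquad \Ld u=f\quad\text{in }\Omega\cap\{u>\varphi\}.$$
No exterior condition is imposed. The free boundary is $\cF=\Omega\cap\partial\{u>\varphi\}$. We write
$$\ell(r)=\big|\log\min\{r,\tfrac1{10}\}\big|^{-1},\qquad a_\pm=\max\{\pm a,0\}.$$

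The linear theory of $\Ld$ begins with Chen and Weth \cite{CW19}. For operators with kernels of this strength, Kassmann and Mimica \cite{KM17} obtained a logarithmic modulus of continuity, and Chang-Lara and Salda\~na \cite{CLS24} constructed classical solutions. Biswas, Roy, Sen and Sharma \cite{BRSS} recently proved interior H\"older estimates and a Harnack inequality, and their paper is our starting point. At the boundary of a fixed smooth domain, solutions behave like $\ell(\dist)^{1/2}$. This is due to Hern\'andez-Santamar\'ia, L\'opez R\'ios and Salda\~na \cite{HSLS}, and was refined in \cite{FBR}.

For operators of positive order, the obstacle problem is well developed. The case of the Laplacian goes back to Caffarelli \cite{C77} and to Kinderlehrer and Nirenberg \cite{KN77}. For $(-\Delta)^s$, Caffarelli, Salsa and Silvestre \cite{CSS08} proved the optimal $C^{1,s}$ estimate and the regularity of the free boundary near regular points. Caffarelli, Ros-Oton and Serra \cite{CRS17} treated more general stable operators, and higher regularity was obtained in \cite{JN17,KRS19,AR20}. Focardi and Spadaro \cite{FS18} proved that, for the zero obstacle, the whole free boundary is rectifiable and has locally finite measure.

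The analysis of free boundary points in \cite{CSS08,CRS17,FS18} rests on blow-ups that solve an equation of the same type. This is not available at order zero, because rescaling by $r$ turns $\Ld$ into $\Ld+2\log\frac1r$. The closest earlier result that we know is due to Danielli, Petrosyan and Pop \cite{DPP19}. They proved existence, uniqueness and H\"older or Lipschitz continuity for a class of obstacle problems that includes the variance gamma processes of mathematical finance. These have kernels of order zero, and the symmetric one has symbol $\log(1+|\xi|^2)$. In one dimension, some of the associated optimal stopping problems can be solved by Wiener--Hopf factorization \cite{M02}. To our knowledge, the following two questions have been open for every operator of order zero when $n\geq2$.
\begin{enumerate}
\item[(A)] What is the optimal regularity of solutions of the obstacle problem?
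\item[(B)] How regular is the free boundary, and what happens at its exceptional points?
\end{enumerate}
Our first theorem answers (A).

\begin{thm}[Optimal regularity]\label{T1.1}
Let $u$ solve \eqref{E1.2}. Then $u\in C^1(\Omega)$, and for $\Omega_1\Subset\Omega$ and $x,y\in\Omega_1$,
$$|\nabla u(x)-\nabla u(y)|\leq C\left(\norm{u}_{L^\infty(\Omega)}+\norm{u}_{L^1_0}+\norm{f}_{C^3(\Omega)}+\norm{\varphi}_{C^4(\Omega)}\right)\ell(|x-y|)^{1/2},$$
where $C$ depends only on $n,\Omega_1$ and $\Omega$. The modulus $\ell^{1/2}$ cannot be replaced by any modulus that is $o(\ell^{1/2})$.
\end{thm}

The next two theorems concern (B).

\begin{thm}[Smoothness of the free boundary]\label{T1.2}
Let $u$ solve \eqref{E1.2}. For every $x\in\cF$ there is $b(x)\in\Rn$ such that
$$(u-\varphi)(x+y)=\frac{(b(x)\cdot y)_+}{\sqrt{2\log(1/|y|)}}+O\big(|y|\,\ell(|y|)^{3/2}\big)\quad\text{as }y\to0 .$$
The set of regular points $\{x\in\cF: b(x)\neq0\}$ is open in $\cF$ and is a $C^\infty$ hypersurface. At all other points of $\cF$ we have $(u-\varphi)(x+y)=O(|y|^{2-\epsilon})$ for every $\epsilon>0$.
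\end{thm}

For a function $Q$ on $\mathbb S^{n-1}$, let $\norm{Q}$ be its $L^2$ norm for the normalized surface measure. We identify homogeneous polynomials of degree $k$ with their restrictions to the sphere, and denote by $\Pi_k$ the orthogonal projection onto them.

\begin{thm}[Structure of the whole free boundary]\label{T1.3}
Let $u$ solve \eqref{E1.2}, with $f$ and $\varphi$ real analytic.

\textup{(a)} The set $\cF$ is countably $(n-1)$-rectifiable. For $\Omega_1\Subset\Omega$, there is $C$, depending on $u$, such that $\cF\cap\Omega_1$ can be covered by $C\delta^{1-n}$ balls of radius $\delta$ for every $\delta\in(0,1)$. In particular, $\mathcal H^{n-1}(\cF\cap\Omega_1)<\infty$.

\textup{(b)} For every $x\in\cF$ there are an integer $k\geq1$ and nonzero homogeneous polynomials $Q_r$ of degree $k$ such that, for small $r$ and $|y|<r$,
$$\big(Q_r(y)-C\ell(r)r^k\norm{Q_r}\big)_+\leq(u-\varphi)(x+y)\leq\big(Q_r(y)+C\ell(r)r^k\norm{Q_r}\big)_+ .$$
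As $r\to0$, exactly one of the following occurs.
\begin{enumerate}
\item[(i)] $k$ is odd, and $\ell(r)^{-1/2}Q_r$ converges to a nonzero polynomial.
\item[(ii)] $k$ is even, and $Q_r$ converges to a nonzero polynomial $Q\geq0$.
\item[(iii)] $k$ is even, and $\ell(r)^{-1}Q_r$ converges to a nonzero polynomial $Q\leq0$.
\item[(iv)] $k$ is even, $\norm{Q_r}=\ell(r)^{\gamma+o(1)}$ for some $\gamma\in(0,1)$, and every limit point $Q$ of $Q_r/\norm{Q_r}$ changes sign and satisfies $\Pi_k(Q_-)=-\gamma Q$.
\end{enumerate}
The points of type \textup{(iv)} form a set of Hausdorff dimension at most $n-2$, which is empty if $n=1$.
\end{thm}

Regular points are those with $k=1$. We know of no comparable list of blow-ups for $(-\Delta)^s$ when $n\geq2$. We do not prove that the limit in case (iv) is unique. Theorems~\ref{T1.1} and~\ref{T1.2} are proved for a class of kernels of order zero that also contains $\log(1-\Delta)$, see Theorems~\ref{T3.1} and~\ref{T4.1}.

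The proofs turn the divergent term $2\log\frac1r$ to advantage. If the kernel is cut at radius $r$, the mass of its outer part acts as a large absorption. As a result $u-\varphi$ is trapped, on every ball of radius $r$, between the positive parts of two nearby polynomials. These polynomials obey an ordinary differential equation in $r$, up to an integrable error. For $\Ld$, their leading part follows the gradient flow of the convex function $\frac12\norm{Q_-}^2$, in the time variable $\log\log\frac1r$. This finite-dimensional flow takes the place of monotonicity formulas and Liouville theorems.

Several ingredients come from earlier work. The function $W_r$ below is a variant of the extension of Chen, Hauer and Weth \cite{CHW}. The use of level set coordinates and of quotients of derivatives follows \cite{KN77,DS15}. Lemma~\ref{L4.3} is proved by the Ishii--Lions method \cite{IL90}, which was applied to $\Ld$ in \cite{BRSS}. Lemma~\ref{L5.1} is a Carleman inequality of the type used by Jerison and Kenig \cite{JK85} and, for $(-\Delta)^s$, by Prasad \cite{P26}. Lemma~\ref{L5.3} uses the classical fact that a convex gradient flow does not increase the distance to any minimizer. The final covering argument is modelled on Naber and Valtorta \cite{NV17}.

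Section~\ref{S2} contains the trapping lemma and its first consequences. Optimal regularity is proved in Section~\ref{S3}, smoothness of the regular free boundary in Section~\ref{S4}, and Theorem~\ref{T1.3} in Section~\ref{S5}.

\section{Truncation of the kernel and preliminary results}\label{S2}
Until the end of Section~\ref{S4}, $K\in C^\infty(\Rn\setminus\{0\})$ is any even nonnegative function with
\begin{equation}\label{E2.1}
K(z)\geq\kappa^{-1}|z|^{-n}\quad(0<|z|\leq1),\qquad |D^jK(z)|\leq\kappa_j|z|^{-n-j}\quad(z\neq0,\ j\geq0).
\end{equation}
Given $c_L\in\R$ of either sign, we put
$$Lu(x)=\int_{\Rn}\big(u(x)\mathbf 1_{B_1}(z)-u(x+z)\big)K(z)\dd z+c_Lu(x),$$
and we consider solutions, defined as before, of
\begin{equation}\label{E2.2}
\min\{Lu-f,\ u-\varphi\}=0\quad\text{in }\Omega.
\end{equation}

We first localize. Fix open sets $\Omega_1\Subset\Omega_2\Subset\Omega_3\Subset\Omega$ and $\chi\in C_c^\infty(\Omega)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\overline\Omega_3$. Set
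$$v=\chi(u-\varphi),\qquad F=f-L(\chi\varphi)-L((1-\chi)u).$$
Then $v\in C_c(\Rn)$, $F$ is smooth near $\overline\Omega_3$, and $Lv-F=Lu-f$ in $\Omega_3$. Thus
\begin{equation}\label{E2.3}
v\geq0,\qquad Lv\geq F\ \text{ in }\Omega_3,\qquad Lv=F\ \text{ in }\Omega_3\cap\{v>0\}.
\end{equation}
The quantity $\norm{v}_\infty+\norm{F}_{C^3(\Omega_3)}$ is controlled by the sum of norms in Theorem~\ref{T1.1}. Since \eqref{E2.3} is positively homogeneous, we assume that it is at most $1$. From now on $x\in\Omega_2$ and $0<r\leq r_0$, where $r_0$ is small and may be decreased as we go. Constants $C$ do not depend on $x$ or $r$. We write $t=\log\frac1r$ and denote $\partial_t$ by a dot.

Let $\theta$ be a smooth, radially nondecreasing function with $\theta=0$ in $B_{1/2}$ and $\theta=1$ outside $B_1$. Define $K_r(z)=\theta(z/r)K(z)$ and
$$m=m(r)=c_L+\int_{B_1}K_r,\qquad E_rh(y)=\int\big(h(y)-h(y+z)\big)(K-K_r)(z)\dd z,\qquad W_r=\frac{K_r*v+F}{m}.$$
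The operator $E_r$ has range $r$, and $W_r$ is smooth in $\Omega_3$. The kernel $\dot K_r$ is even, nonnegative and supported in $\overline B_r$. By \eqref{E2.1},
$$m\asymp t,\qquad 0\leq\dot m=\int\dot K_r\leq C,\qquad \int|D^j\dot K_r|\leq C_jr^{-j}.$$
Everything below rests on the two identities
\begin{equation}\label{E2.4}
Lv-F=(m+E_r)v-mW_r,\q\partial_t(mW_r)=\dot K_r*v .
\end{equation}

\begin{lem}[Trapping]\label{L2.1}
Let $A=\sup_{B_{3r}(x)}\big(v+|W_r|+r|\nabla W_r|\big)$. Then
$$\Big(W_r-\frac{CA}m\Big)_+\leq v\leq\Big(W_r+\frac{CA}m\Big)_+\quad\text{in }B_r(x).$$
\end{lem}

\begin{proof}
We use the following maximum principle. Suppose that $h\in C(\overline B_{3r}(x))$, that $h\leq0$ outside $B_{2r}(x)$, and that $(m+E_r)h\leq0$ in $\{h>0\}$ in the sense of distributions. Then $h\leq0$. Otherwise a fine mollification of $h$ attains a positive maximum close to the set where $h$ is maximal, and there it satisfies the inequality pointwise. This is impossible, since $m>0$ and $E_r$ is nonnegative at a maximum point.

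Choose a smooth $0\leq\zeta\leq1$ with $\zeta=0$ in $B_r(x)$, $\zeta=1$ outside $B_{2r}(x)$ and $|\nabla\zeta|\leq2/r$. Put
$$\underline h=W_r-\frac{CA}m-A\zeta,\qquad \overline h=\Big(W_r+\frac{CA}m+A\zeta\Big)_+ .$$
Both functions have Lipschitz constant at most $3A/r$ in $B_{3r}(x)$. If $C$ is large, it follows that $|E_r\underline h|,|E_r\overline h|\leq CA$ in $B_{2r}(x)$, and hence
$$(m+E_r)\underline h\leq mW_r\leq(m+E_r)\overline h\quad\text{in }B_{2r}(x).$$
Moreover, $\underline h\leq v\leq\overline h$ in $\overline B_{3r}(x)\setminus B_{2r}(x)$. By \eqref{E2.3} and \eqref{E2.4} we have $(m+E_r)v\geq mW_r$, with equality in $\{v>\overline h\}\subset\{v>0\}$. The maximum principle therefore applies to $\underline h-v$ and to $v-\overline h$.
\end{proof}

\begin{lem}[Interior estimate]\label{L2.2}
If $v>0$ in $B_{2r}(x)$, then $v$ is smooth near $x$, and for every $j\geq0$,
$$r^j|D^j(v-W_r)(x)|\leq\frac{C_j}m\sup_{B_{3r}(x)}\Big(v+\sum_{i\leq j+1}r^i|D^iW_r|\Big).$$
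\end{lem}

\begin{proof}
Call the supremum $A$, and rescale so that $B_r(x)$ becomes $B_1$. Then $E_r$ becomes an operator $E$ whose kernel $J\geq0$ is supported in $\overline B_1$ and obeys the upper bounds in \eqref{E2.1} uniformly in $r$. Its symbol $e(\xi)=\int(1-\cos z\cdot\xi)J(z)\dd z$ is nonnegative. For $\alpha\neq0$, $\partial^\alpha e$ is a multiple of the Fourier transform of $z^\alpha J$, so $|\partial^\alpha e|\leq C_\alpha(1+|\xi|)^{-|\alpha|}$. Hence $m/(m+e)$ is a symbol of order zero, uniformly in $m\geq1$. The resolvent $(m+E)^{-1}$ is convolution with a positive measure $G$ of mass $1/m$. By the symbol bounds, $G$ is smooth off the origin and $|D^jG(z)|\leq C_jm^{-1}|z|^{-n-j}$.

The function $h=v-W_r$ solves $(m+E)h=-EW_r$ in $B_2$. Take $\eta\in C_c^\infty(B_2)$ with $\eta=1$ in $B_1$. Then $\eta h=G*g$, where
$$g(y)=-\eta(y)EW_r(y)+\int\big(\eta(y)-\eta(z)\big)h(z)J(y-z)\dd z .$$
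This function is supported in $B_3$, and $\norm{g}_\infty+\norm{g}_{C^j(B_{1/2})}\leq C_jA$. Split $g$ into a part supported in $B_{1/2}$ and a part vanishing in $B_{1/4}$. The mass of $G$ controls the contribution of the first part to $\norm{h}_{C^j(B_{1/8})}$, and the bounds on $D^jG$ control that of the second.
\end{proof}

Now fix an integer $N\geq1$ and $\beta\in(0,1)$. We take $\beta=\frac12$ unless stated otherwise. For a smooth $h$, let $[h]^j_x(y)=\sum_{|\alpha|=j}\partial^\alpha h(x)y^\alpha/\alpha!$. Define
$$P^j=P^j_{x,r}=[W_r]^j_x,\qquad P=\sum_{j=0}^NP^j,\qquad S(x,r)=\max_{0\leq j\leq N}r^j\norm{P^j},$$
$$M(x,r)=\sup_{B_r(x)}v,\qquad T(x,r)=\max\Big\{r^{N+\beta},\ \sup_{R\geq r}\Big(\frac rR\Big)^{N+\beta}M(x,R)\Big\}.$$
Thus $S$ is the size of the Taylor polynomial of $W_r$ on $B_r$, and $T$ measures the tail of $v$.

\begin{prop}\label{P2.3}
With $\eps=\eps(x,r)=C(S+T)/m$, the following hold.
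\begin{enumerate}
\item[(i)] $r^j|D^jW_r|\leq C_jT/m$ in $B_{5r}(x)$ for $j\geq N+1$.
\item[(ii)] $(P(y)-\eps)_+\leq v(x+y)\leq(P(y)+\eps)_+$ for $|y|<r$. In particular, $|P(y)|\leq\eps$ if $|y|<r$ and $x+y\in\cF$.
\item[(iii)] For $j\leq N$,
$$r^j\norm{\partial_t(mP^j)}\leq CM(x,r),\qquad r^j\norm{\partial_t(mP^j)-[\dot K_r*P_+]^j_0}\leq C\eps .$$
\end{enumerate}
\end{prop}

\begin{proof}
We have $|D^jK_r(z)|\leq C_j|z|^{-n-j}\mathbf 1_{\{|z|\geq r/2\}}$. So for $j\geq N+1$, in $B_{5r}(x)$,
$$|D^jK_r*v|\leq CT\int_{r/2}^\infty R^{-j-1}(R/r)^{N+\beta}\dd R\leq CTr^{-j}.$$
Also $r^j|D^jF|\leq Cr^{N+1}\leq CT$. This proves (i). By Taylor's formula, $|W_r(x+\cdot)-P|\leq CT/m$ in $B_{5r}$, and the number $A$ of Lemma~\ref{L2.1} is at most $C(S+T)$. This gives the two inequalities in (ii). If $P(y)>\eps$, they imply $v(x+y)>0$. If $P(y)<-\eps$, they imply $v=0$ near $x+y$. In neither case is $x+y$ in $\cF$. Finally, $\partial_t(mP^j)=[\dot K_r*v]^j_x$ by \eqref{E2.4}, and this involves only the values of $v$ in $\overline B_r(x)$. So (iii) follows from (ii).
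\end{proof}

\begin{lem}[Dichotomy]\label{L2.4}
For each $x_0\in\Omega_2$, one of the following holds.
\begin{enumerate}
\item[(a)] There are a neighbourhood $U$ of $x_0$ and $r_1>0$ such that $T(x,r)\leq CS(x,r)$ for all $x\in U$ and $r\leq r_1$.
\item[(b)] $S(x_0,r)+T(x_0,r)=O(r^{N+\beta})$ as $r\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_0\geq1$ be such that $|P|\leq C_0S$ in $B_r$, and set $\Lambda=2^{N+3}C_0$. We suppress $x$. For $r/2\leq r'\leq r$, the definition of $T$ and Proposition~\ref{P2.3} give
\begin{gather*}
T(r')\leq\max\{(r'/r)^{N+\beta}T(r),\ M(r)\},\qquad M(r)\leq C_0S(r)+\eps(r),\\
S(r')\geq2^{-N}\big(S(r)-C\eps(r)\big).
\end{gather*}
Suppose that $T(r)\leq\Lambda S(r)$. If $r_0$ is small, then $M(r)\leq2C_0S(r)\leq2^{-N-\beta}\Lambda S(r)$ and $S(r')\geq2^{-N-\beta}S(r)$. Hence $T(r/2)\leq\Lambda S(r/2)$, and $T(r')\leq2^{N+1}\Lambda S(r')$ in between. By induction, the last inequality holds for all $r'\leq r$. Both $S$ and $T$ are continuous in $x$. So (a) holds if $T(x_0,r)<\Lambda S(x_0,r)$ for a single $r\leq r_0$.

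Otherwise $S(x_0,r)\leq T(x_0,r)/\Lambda$ for all $r\leq r_0$. Then $M(r)\leq2^{-N-1}T(r)$, so $T(r/2)\leq2^{-N-\beta}T(r)$, and (b) follows.
\end{proof}

\section{Optimal regularity}\label{S3}
Let $\fm(r)=\int_{B_1\setminus B_r}K$, so that $\fm(r)=m(r)+O(1)\asymp1/\ell(r)$ for small $r$. We prove the following more precise form of Theorem~\ref{T1.1}.

\begin{thm}\label{T3.1}
Let $u$ solve \eqref{E2.2}, and let $v$ be as in Section~\ref{S2}. There is a map $b:\cF\cap\Omega_2\to\Rn$, with $|b|\leq C$ and $|b(x)-b(x')|\leq C\ell(|x-x'|)$, such that for small $y\neq0$,
\begin{equation}\label{E3.1}
\big(b(x)\cdot y-C|y|\ell(|y|)\big)_+\leq\sqrt{\fm(|y|)}\;v(x+y)\leq\big(b(x)\cdot y+C|y|\ell(|y|)\big)_+ .
\end{equation}
If $y$ is near $\overline\Omega_1$, $d=\dist(y,\{v=0\})$ is small and positive, and $x$ is a nearest point of $\{v=0\}$ to $y$, then
\begin{equation}\label{E3.2}
\big|\nabla v(y)-\fm(d)^{-1/2}b(x)\big|+d\,|D^2v(y)|\leq C\ell(d)^{3/2}.
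\end{equation}
Moreover, $v\in C^1(\Omega_1)$ and $|\nabla v(y)-\nabla v(y')|\leq C\ell(|y-y'|)^{1/2}$ in $\Omega_1$. Here $C$ depends only on $n$, $L$ and the sets $\Omega_i,\Omega$. Finally, if $b(x)=0$, then
\begin{equation}\label{E3.3}
M(x,r)+r|\nabla W_r(x)|=O(r^{1+\beta})\quad\text{for every }\beta<1.
\end{equation}
\end{thm}

\begin{proof}
Take $N=1$. For $x\in\cF\cap\Omega_2$, write $a=\nabla W_r(x)$ and $b_r=b_r(x)=\sqrt m\,a$.

\medskip
\noindent\underline{An equation for $b_r$:} Proposition~\ref{P2.3}(ii) with $y=0$ gives $|W_r(x)|\leq\eps$. Since $m$ is large, we deduce that
\begin{equation}\label{E3.4}
S\leq C\Big(r|a|+\frac Tm\Big),\qquad \eps\leq\frac Cm(r|a|+T),
\end{equation}
and that
\begin{equation}\label{E3.5}
(a\cdot y-2\eps)_+\leq v(x+y)\leq(a\cdot y+2\eps)_+\quad\text{for }|y|<r .
\end{equation}
As $\dot K_r$ is even, the gradient of $\dot K_r*(a\cdot y)_+$ at the origin is $a\int_{\{a\cdot z>0\}}\dot K_r=\frac12\dot ma$. Therefore \eqref{E2.4} and \eqref{E3.5} give $\partial_t(ma)=\frac12\dot ma+O(\eps/r)$. On the other hand, $\partial_t(ma)=\frac12\dot ma+\sqrt m\,\dot b_r$. Hence
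\begin{equation}\label{E3.6}
|\dot b_r|\leq\frac C{m^2}\Big(|b_r|+\frac{\sqrt m\,T}r\Big).
\end{equation}

\medskip
\noindent\underline{Growth at the free boundary:} Let $\beta=\frac12$, and define
$$\Theta(r)=\sup_{r\leq R\leq r_0}\frac{\sqrt{m(R)}\,M(x,R)}R,\qquad B(r)=\sup_{r\leq R\leq r_0}|b_R| .$$
The function $R\mapsto Rm(R)$ is increasing on $(0,r_0]$, and $v\leq1$. So the definition of $T$ gives $\sqrt m\,T/r\leq\Theta(r)+C_*$, where $C_*=\sqrt{m(r_0)}/r_0$. By \eqref{E3.4} and \eqref{E3.5},
$$\frac{\sqrt m\,M(x,r)}r\leq|b_r|+\frac Cm\big(|b_r|+\Theta(r)+C_*\big),$$
with $C$ independent of $r_0$. We fix $r_0$ so that $C/m\leq\frac12$, and obtain $\Theta\leq3B+C_*$. Now \eqref{E3.6} yields $|\dot b_r|\leq C(1+B(r))m^{-2}$. Since $m^{-2}$ is integrable in $t$, Gronwall's lemma shows that $B$ is bounded. Thus $b(x)=\lim_{r\to0}b_r(x)$ exists, and
\begin{equation}\label{E3.7}
|b_r(x)-b(x)|\leq\frac Cm,\qquad S+T\leq Crm^{-1/2},\qquad\eps\leq Crm^{-3/2}.
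\end{equation}
Taking $r=2|y|$ in \eqref{E3.5} proves \eqref{E3.1}. By Proposition~\ref{P2.3}(i),
\begin{equation}\label{E3.8}
r|D^2W_r|+r^2|D^3W_r|\leq Cm^{-3/2}\quad\text{in }B_{5r}(x).
\end{equation}
With $r=|x-x'|$, this gives $|b_r(x)-b_r(x')|\leq C/m$, and so $|b(x)-b(x')|\leq C\ell(r)$.

\medskip
\noindent\underline{The gradient:} Let $y,d,x$ be as in the statement. Then $x\in\cF$. Apply Lemma~\ref{L2.2} at $y$ with $r=d/2$, noting that $B_{3r}(y)\subset B_{5r}(x)$. By \eqref{E3.7} and \eqref{E3.8}, the supremum in that lemma is at most $Crm^{-1/2}$ for $j\leq2$. Hence
$$|\nabla v(y)-\nabla W_r(x)|+r|D^2v(y)|\leq Cm^{-3/2},$$
which implies \eqref{E3.2}. If $d$ is not small, Lemma~\ref{L2.2} with a fixed $r$ bounds $\nabla v$ and $D^2v$. On $\{v=0\}$, the function $v$ is differentiable with $\nabla v=0$, by \eqref{E3.1}.

Now let $\delta=|y-y'|$ be small, and let $d$ be the larger of the distances of $y,y'$ to $\{v=0\}$. If $d\leq\sqrt\delta$, both gradients are $O(\ell(\delta)^{1/2})$. If $d>\sqrt\delta$, then $|D^2v|\leq C\delta^{-1/2}$ on the segment $[y,y']$, and so $|\nabla v(y)-\nabla v(y')|\leq C\sqrt\delta$.

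\medskip
\noindent\underline{Points with $b(x)=0$:} The estimates \eqref{E3.4} and \eqref{E3.6} hold for any $\beta\in(0,1)$, and $b_r$ does not depend on $\beta$. Suppose that alternative (a) of Lemma~\ref{L2.4} holds at $x$. Then \eqref{E3.4} gives $0<T\leq Cr|a|$ for small $r$, and \eqref{E3.6} becomes $|\dot b_r|\leq C|b_r|m^{-2}$. So $\log|b_r|$ stays bounded, and $b(x)\neq0$. If $b(x)=0$, we are therefore in alternative (b), which contains \eqref{E3.3}.
\end{proof}

Regular points do occur, for every $L$.

\begin{exam}\label{Ex3.2}
Fix a small $r$, and let $X$ be the L\'evy process generated by $-E_r$. Set
$$h(x)=\sup_\tau\ \mathbb E\int_0^\tau me^{-ms}(x+X_s)\cdot e_n\dd s,$$
where $\tau$ ranges over stopping times. This is a nondecreasing Lipschitz function of $x_n$. By dynamic programming it solves $\min\{(m+E_r)h-mx_n,\ h\}=0$ in $\Rn$. Taking $\tau=\infty$ gives $h\geq x_n$. Also $h\leq(x_n+C)_+$, since the right side is a supersolution for large $C$. So there is a point $x\in\partial\{h>0\}$.

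Let $v$ be the product of $h$ and a cutoff equal to $1$ in $B_2(x)$, and let $F=mx_n-K_r*v$. By \eqref{E2.4}, $v$ solves the obstacle problem for $L$ in $B_1(x)$, with obstacle $0$ and smooth right side $F$. For $r'<r$, we have in $B_1(x)$
$$m(r')W_{r'}=m(r)x_n+(K_{r'}-K_r)*h,$$
and therefore $\partial_nW_{r'}\geq m(r)/m(r')$. This contradicts \eqref{E3.3}, so $b(x)\neq0$.
\end{exam}

\begin{proof}[Proof of Theorem~\ref{T1.1}]
Apply Theorem~\ref{T3.1} with $K=c_n|z|^{-n}$ and $c_L=\rho_n$, and recall that $u=v+\varphi$ in $\Omega_1$. In Example~\ref{Ex3.2} we have $\nabla v(x)=0$, while $|\nabla v(x+de_n)|\asymp\ell(d)^{1/2}$ by \eqref{E3.2}. So the modulus is optimal.
\end{proof}

\section{Smoothness of the regular free boundary}\label{S4}
The aim of this section is the following result.

\begin{thm}\label{T4.1}
Let $u$ solve \eqref{E2.2}, and let $x_0\in\cF$ with $b(x_0)\neq0$. Then, near $x_0$ and after a rotation, $\{u>\varphi\}=\{y_n>g(y')\}$ with $g\in C^\infty$.
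\end{thm}

We may assume that $x_0=0\in\Omega_1$ and that $b(0)$ is a positive multiple of $e_n$. By \eqref{E3.1} and the continuity of $b$, at each $x\in\cF$ near $0$ the set $\{v>0\}$ contains a cone of fixed size with vertex $x$ and axis $e_n$. The set $\{v=0\}$ contains the opposite cone. So $\{v>0\}=\{y_n>g(y')\}$ near $0$, with $g$ Lipschitz. This settles the case $n=1$.

Let $n\geq2$, and put $w=\partial_nv$ and $q_i=\partial_iv/w$ for $i<n$. With $d$ and $x$ as in \eqref{E3.2}, we have in $\{v>0\}$, near $0$,
\begin{equation}\label{E4.1}
w\asymp\ell(d)^{1/2},\qquad q_i(y)=\frac{b_i(x)}{b_n(x)}+O(\ell(d)),\qquad|\nabla q_i|\leq\frac Cd .
\end{equation}
In particular, $q_i$ extends continuously to $\cF$. Integrating $w$ vertically gives $v\asymp d\,\ell(d)^{1/2}$, and so $w\asymp\ell(v)^{1/2}$.

We now flatten all level sets of $v$ at once. For $\xi$ in a small closed half-ball $D=\{|\xi|\leq R,\ \xi_n\geq0\}$, define $H(\xi)\geq g(\xi')$ by
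$$v(\xi',H(\xi))=v(0,\xi_n),\qquad\text{and set}\quad\Phi(\xi)=(\xi',H(\xi)).$$
Then $H(\xi',0)=g(\xi')$ and $\partial_iH=-q_i\circ\Phi$ for $i<n$. Since $w\asymp\ell(v)^{1/2}$, we also have $\partial_nH=w(0,\xi_n)/w(\Phi(\xi))\asymp1$. Thus $\Phi$ is a bi-Lipschitz map of $D$ onto a neighbourhood of $0$ in $\overline{\{v>0\}}$. It pulls $w\dd y$ back to the measure
$$\dd\mu(\eta)=w(0,\eta_n)\dd\eta,$$
which has bounded density and is invariant under translations in $\eta'$.

Fix $r\ll R$, and put $J=K-K_r$ and $F_r=m(r)W_r$. We abbreviate $\langle h\rangle=h(\xi)-h(\eta)$, and define
$$\cL Q(\xi)=\int\langle Q\rangle\,\cJ(\xi,\eta)\dd\mu(\eta),\qquad\cJ(\xi,\eta)=J(\langle\Phi\rangle).$$
This operator has range $Cr$. Each step below holds \emph{after shrinking}, that is, after reducing the radius of the half-ball by a fixed multiple of $r$. Any given number of steps can be carried out in the half-ball of radius $R/2$, if $r$ is chosen small enough.

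\begin{lem}\label{L4.2}
Let $i<n$. After shrinking, at every point of $D$, including those with $\xi_n=0$, the integral $\cL(\partial_iH)$ converges absolutely and
\begin{equation}\label{E4.2}
\cL(\partial_iH)=-\partial_i(F_r\circ\Phi).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{E2.4}, $(m+E_r)\partial_jv=\partial_jF_r$ in $\{v>0\}$ for $j=1,\dots,n$. This holds pointwise, because $\partial_jv$ is continuous, and smooth in $\{v>0\}$. Subtracting $q_i$ times the equation for $j=n$ from the one for $j=i$, we obtain
$$\int\big(q_i(y)-q_i(z)\big)J(y-z)w(z)\dd z=\partial_iF_r(y)-q_i(y)\partial_nF_r(y).$$
This is \eqref{E4.2} for $\xi_n>0$. Let $d=\dist(y,\{v=0\})$. By \eqref{E4.1}, the ball $|z-y|<d/2$ contributes $O(\ell(d)^{1/2})$ to the integral. Outside this ball, \eqref{E4.1} and the modulus of continuity of $b$ bound the integrand by $C\ell(|y-z|)^{3/2}|y-z|^{-n}$, which is integrable near $z=y$. So we may let $d\to0$ by dominated convergence.
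\end{proof}

We record the properties of the kernel. It satisfies $0\leq\cJ\leq C|\xi-\eta|^{-n}$ and
\begin{equation}\label{E4.3}
|\cJ(\xi,\eta)-\cJ(\bar\xi,\eta)|\leq C|\xi-\bar\xi|\,|\xi-\eta|^{-n-1}\quad\text{if }|\xi-\eta|\geq2|\xi-\bar\xi| .
\end{equation}
A fixed fraction of the sphere $|\eta-\xi|=s$ lies in $\{\eta_n\geq s/2\}$. So \eqref{E4.1} gives, uniformly in $\xi$,
\begin{equation}\label{E4.4}
\int_{|\eta-\xi|>\delta}\cJ(\xi,\eta)\dd\mu(\eta)\geq C^{-1}\int_\delta^{r/C}\ell(s)^{1/2}\frac{\dd s}s\longrightarrow\infty\quad\text{as }\delta\to0 .
\end{equation}

\begin{lem}\label{L4.3}
Let $0<\alpha<1$, let $c$ be Lipschitz, and let $Q\in C(D)$. Suppose that, after shrinking, $\cL Q$ converges absolutely and $\cL Q+cQ=G$ at every point. Then, after shrinking again,
$$\norm{Q}_{C^\alpha}\leq C\big(\norm{Q}_{L^\infty}+\norm{G}_{C^\alpha}\big).$$
\end{lem}

\begin{proof}
For a smooth cutoff $\zeta$ we have $\cL(\zeta Q)=\zeta\cL Q+\int\langle\zeta\rangle Q(\eta)\cJ\dd\mu$. By \eqref{E4.3}, the last term has modulus of continuity $C\norm{Q}_\infty\delta|\log\delta|$. We may thus assume that $Q$ is supported well inside the half-ball where the equation holds, and that $\norm{Q}_\infty+\norm{G}_{C^\alpha}\leq1$.

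Suppose that, for a large $A$, the function $Q(\xi)-Q(\bar\xi)-A|\xi-\bar\xi|^\alpha$ has a positive maximum $\sigma$, attained at $(\xi,\bar\xi)$. Put $\delta=|\xi-\bar\xi|$ and $Z=Q(\xi)-Q(\bar\xi)=A\delta^\alpha+\sigma$. Then $0<\delta\leq(2/A)^{1/\alpha}$. By maximality, for every $\eta$,
$$Q(\xi)-Q(\eta)\geq-A|\xi-\eta|^\alpha,\quad Q(\bar\xi)-Q(\eta)\leq A|\bar\xi-\eta|^\alpha,\quad|Q(\bar\xi)-Q(\eta)|\leq A|\bar\xi-\eta|^\alpha+\sigma .$$
By the first two inequalities, the ball $|\eta-\xi|\leq2\delta$ contributes at least $-CA\delta^\alpha$ to $\cL Q(\xi)-\cL Q(\bar\xi)$. Its complement contributes
$$Z\int_{|\eta-\xi|>2\delta}\cJ(\xi,\eta)\dd\mu+\int_{|\eta-\xi|>2\delta}\big(Q(\bar\xi)-Q(\eta)\big)\big(\cJ(\xi,\eta)-\cJ(\bar\xi,\eta)\big)\dd\mu .$$
The third inequality and \eqref{E4.3} bound the last integral by $C(A\delta^\alpha+\sigma)=CZ$. The equation gives $\cL Q(\xi)-\cL Q(\bar\xi)\leq C(\delta^\alpha+Z)\leq CZ$. Dividing by $Z$, we get $\int_{|\eta-\xi|>2\delta}\cJ\dd\mu\leq C$, with $C$ independent of $A$. For large $A$ this contradicts \eqref{E4.4}.
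\end{proof}

Differentiating \eqref{E4.2} produces the multilinear expressions
$$\cI_\Psi(g_1,\dots,g_p)(\xi)=\int\langle g_1\rangle\cdots\langle g_p\rangle\,(\partial_n^{p-1}J)(\langle\Psi\rangle)\dd\mu(\eta),$$
where $\Psi$ is bi-Lipschitz. Note that $\cI_\Phi(g_1)=\cL g_1$.

\begin{lem}\label{L4.4}
Let $p\geq2$, $\alpha<1$ and $\alpha'=1-p(1-\alpha)>0$. Then, after shrinking,
$$\norm{\cI_\Psi(g_1,\dots,g_p)}_{C^{\alpha'}}\leq C\prod_{a=1}^p\norm{g_a}_{C^\alpha},$$
where $C$ depends on $\Psi$ only through its bi-Lipschitz constant.
\end{lem}

\begin{proof}
Normalize the $g_a$. The integrand is $O(|\xi-\eta|^{\alpha'-n})$, so the ball $|\eta-\xi|\leq2\delta$ contributes $O(\delta^{\alpha'})$. Outside this ball, moving $\xi$ by $\delta$ changes the integrand by at most $C\delta^\alpha|\xi-\eta|^{\alpha'-\alpha-n}$. Since $\alpha'<\alpha$, this also integrates to $O(\delta^{\alpha'})$.
\end{proof}

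\begin{proof}[Proof of Theorem~\ref{T4.1}]
Let $\mathcal C=\bigcap_{\alpha<1}C^\alpha$, and let $c=(\partial_nF_r)\circ\Phi$. Derivatives in $\xi'$ will be called tangential. We prove by induction on $j$ that, after shrinking, all tangential derivatives of $H$ of order at most $j$ belong to $\mathcal C$. Since $g=H(\cdot,0)$, this proves the theorem.

Equation \eqref{E4.2} reads $(\cL+c)\partial_iH=-(\partial_iF_r)\circ\Phi$. So the case $j=1$ follows from Lemma~\ref{L4.3}.

Assume the claim for some $j\geq1$. Let $i<n$, and suppose that $g_a,\partial_ig_a\in\mathcal C$. The translation invariance of $\mu$ and dominated convergence give
\begin{equation}\label{E4.5}
\partial_i\cI_\Phi(g_1,\dots,g_p)=\sum_{a=1}^p\cI_\Phi(g_1,\dots,\partial_ig_a,\dots,g_p)+\cI_\Phi(g_1,\dots,g_p,\partial_iH).
\end{equation}
We may therefore differentiate \eqref{E4.2} tangentially $j-1$ times. Each tangential derivative $Q$ of $H$ of order $j$ then solves $\cL Q+cQ=G$, where $G$ is a finite sum of terms of two kinds. The first are terms $\cI_\Phi(g_1,\dots,g_p)$ with $p\geq2$, whose arguments are tangential derivatives of $H$ of order less than $j$. The second are smooth functions of $\xi'$, $H$ and such derivatives. By \eqref{E4.5} and Lemma~\ref{L4.4}, $\partial_iG\in\mathcal C$.

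For small $h$, write $\tau_hQ=Q(\cdot+he_i)$ and $Q^h=(\tau_hQ-Q)/h$. Using the invariance of $\mu$ once more, we find
$$\cL Q^h+cQ^h=G^h-c^h\,\tau_hQ-\int_0^1\cI_{\Phi_s}(\tau_hQ,H^h)\dd s,\qquad\Phi_s(\xi)=\big(\xi',(1-s)H(\xi)+s\tau_hH(\xi)\big).$$
The maps $\Phi_s$ are uniformly bi-Lipschitz, because $H$ is Lipschitz and $\partial_nH\asymp1$. By Lemma~\ref{L4.4}, the right side is bounded in every $C^\alpha$, $\alpha<1$, uniformly in $h$.

The functions $|h|^{1/4}Q^h$ are uniformly bounded, so by Lemma~\ref{L4.3} they are bounded in $C^{3/4}$. Hence the second differences of $Q$ in the direction $e_i$ are $O(|h|^{3/2})$. This implies that $Q$ is Lipschitz in that direction, see \cite[Lemma~5.6]{CC95}. Thus $Q^h$ is uniformly bounded, and Lemma~\ref{L4.3} now bounds it in every $C^\alpha$. Letting $h\to0$, we conclude that $\partial_iQ\in\mathcal C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
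For $\Ld$ we have $\fm(r)=2\log\frac1r$, since $c_n|\mathbb S^{n-1}|=2$. The expansion is \eqref{E3.1}, and it shows that $b$ does not depend on the localization. The regular set is open because $b$ is continuous, and it is smooth by Theorem~\ref{T4.1}. The last assertion follows from \eqref{E3.3}.
\end{proof}

\section{Structure of the whole free boundary}\label{S5}
In this section $L=\Ld$, so that $\dot m=2$, and $f,\varphi$ are real analytic. The operator $\Ld$ is convolution with a distribution that is analytic off the origin. By analytic pseudolocality (see \cite[Chapter~8]{H90}), $F$ is analytic in $\Omega_3$. We first exclude free boundary points of infinite order. Analyticity is used only for this.

\begin{lem}[Carleman inequality]\label{L5.1}
There is an absolute constant $R_0\in(0,1)$ with the following property. Let $h\in C^1_c(B_{R_0})$ be real and vanish to infinite order at $0$. Let $k\geq0$ be an integer, and let $p$ be a real polynomial of degree at most $k$ with $\int_{B_r}|\Ld h-p|^2=O(r^{n+2k+2})$ as $r\to0$. Then
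$$\int\frac{h^2}{|x|^{n+2k+1}}\dd x\leq\int\frac{h\,(\Ld h-p)}{|x|^{n+2k+1}}\dd x .$$
\end{lem}

\begin{proof}
Fix a real spherical harmonic $Y$ of degree $l$, and write $\widetilde\phi(z)=\int\phi(x)Y(x/|x|)|x|^{-z-n}\dd x$. For $-n<\re z<0$, Bochner's formula \cite[Chapter~IV, Theorem~4.1]{SW71} states that
$$\int\widehat\phi(\xi)Y(\xi/|\xi|)|\xi|^z\dd\xi=\lambda_l(z)\widetilde\phi(z),\qquad\lambda_l(z)=c_{n,l}\,2^z\,\frac{\Gamma(\frac{l+n+z}2)}{\Gamma(\frac{l-z}2)},$$
with $c_{n,l}\neq0$. Its proof, by superposition of Gaussians, applies to any $\phi\in L^2$ for which both integrals converge absolutely. The function $\Ld h$ is bounded, is $O(|x|^{-n})$ at infinity, and has Fourier transform $2\log|\xi|\,\widehat h$. So the formula applies to $h$ and to $\Ld h$ when $-n<\re z<-\frac n2$, and gives $\lambda_l\widetilde{\Ld h}=2(\lambda_l\widetilde h)'$. In terms of $G=\Ld h+2h\log|x|$, this reads
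\begin{equation}\label{E5.1}
\widetilde G(z)=\omega_l(z)\widetilde h(z),\qquad\omega_l(z)=2\log2+\psi\Big(\frac{l+n+z}2\Big)+\psi\Big(\frac{l-z}2\Big).
\end{equation}

The function $\widetilde h$ is entire. Write $G=(G-p\mathbf 1_{B_1})+p\mathbf 1_{B_1}$. The transform of the first term is holomorphic in $-n<\re z<k+1$. That of the second is a rational function $\sum_{j\leq k}p_j/(j-z)$, which for $\re z>k$ is the transform of $-p\mathbf 1_{\Rn\setminus B_1}$. By analytic continuation,
$$\widetilde{(G-p)}(z)=\omega_l(z)\widetilde h(z)\quad\text{on the line }\re z=k+\tfrac12 .$$

On this line, both arguments $\zeta$ of $\psi$ in \eqref{E5.1} have $\re\zeta\in\frac14+\frac12\mathbb Z$. If $\re\zeta>0$, then $\re\psi(\zeta)\geq\psi(\re\zeta)\geq\psi(\frac14)$. If $\re\zeta<0$, we use $\psi(\zeta)=\psi(1-\zeta)-\pi\cot\pi\zeta$ and $|\cot\pi\zeta|=1$. Hence $\re\omega_l\geq-C_*$ on the line, with an absolute constant $C_*>0$. Apply Plancherel's theorem in the variable $\log|x|$, and sum over an orthonormal basis of spherical harmonics. This gives
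$$\int\frac{h\,(G-p)}{|x|^{n+2k+1}}\dd x\geq-C_*\int\frac{h^2}{|x|^{n+2k+1}}\dd x .$$
It remains to choose $R_0$ with $2\log(1/R_0)=C_*+1$.
\end{proof}

\begin{prop}\label{P5.2}
At every $x_0\in\cF\cap\Omega_1$, alternative \textup{(a)} of Lemma~\ref{L2.4} holds for some $N$.
\end{prop}

\begin{proof}
Let $x_0=0$, and suppose that (b) holds for every $N$. Then $v$ vanishes to infinite order at $0$. The function $g=\Ld v-F\geq0$ is bounded near $0$, because $v$ is $C^1$ there. Testing \eqref{E2.4} with a standard cutoff that equals $1$ in $B_r$ and is supported in $B_{2r}$, we get
$$\int_{B_r}g\leq Cm\,r^n\big(S(0,r)+T(0,r)\big).$$
So $\int_{B_r}g^2$ also vanishes to infinite order.

Take $\eta\in C_c^\infty(B_{R_0}\cap\Omega_1)$ with $\eta=1$ near $0$, and put $h=\eta v$. Near $0$ we have $\Ld h=g+F_1$, where $F_1=F-\Ld((1-\eta)v)$ is analytic. Let $p$ be the Taylor polynomial of $F_1$ of degree $k$. Then the hypothesis of Lemma~\ref{L5.1} holds. Near $0$ we have $hg=0$, by \eqref{E2.3}. Together with the Cauchy estimates for $F_1$ and the boundedness of $\Ld h$, this gives
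$$|h\,(\Ld h-p)|\leq C^{k+1}|x|^{k+1}|h|\quad\text{in }B_{R_0},$$
with $C$ independent of $k$. Lemma~\ref{L5.1} and the Cauchy--Schwarz inequality now yield
$$\int h^2|x|^{-n-2k-1}\dd x\leq C^{2k+2}\int_{B_1}|x|^{1-n}\dd x .$$
Letting $k\to\infty$, we find that $h=0$ in $B_{1/C}$. This contradicts $0\in\partial\{v>0\}$.
\end{proof}

From now on we fix $N$, $U$ and $r_1$ as in alternative (a), and we consider points $x\in\cF\cap U$ and radii $r\leq r_1$. Thus $0<T\leq CS$ and $\eps\leq CS/m$. We are free to decrease $r_1$.

Let $s_j=r^j\norm{P^j}$. By Proposition~\ref{P2.3}(iii),
\begin{equation}\label{E5.2}
|\dot s_j+js_j|\leq CS/m\quad\text{for a.e. }t .
\end{equation}
The \emph{degree} of $x$ at radius $r$ is the least $k$ with $s_k=S$. It is at least $1$, since $s_0\leq\eps<S$. It is also nonincreasing in $t$. Indeed, whenever the ratio $\max_{j>k}s_j/\max_{j\leq k}s_j$ lies in $[1,2]$, its logarithmic derivative is at most $-1+C/m<0$, by \eqref{E5.2}. So a ratio that is at most $1$ remains so.

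A \emph{window} of $x$ is a maximal interval of times $t$, or of the corresponding radii, on which the degree is constant. There are at most $N$ windows. In a window of degree $k$ with endpoints $t_-\leq t_+\leq\infty$, we put
$$Q=P^k_{x,r},\qquad\hQ=\frac Q{\norm{Q}},\qquad\omega(t)=\frac1m+e^{-(t-t_-)}+e^{-(t_+-t)} .$$
There $s_j/s_k\leq1$, and $\partial_t(s_j/s_k)=(k-j)s_j/s_k+O(1/m)$ by \eqref{E5.2}. We integrate this forward from $t_-$ if $j>k$, and backward from $t_+$ if $j<k$. The result is
\begin{equation}\label{E5.3}
s_j\leq C\omega\,r^k\norm{Q}\quad\text{for }j\neq k .
\end{equation}
Proposition~\ref{P2.3}(ii) then gives, for $|y|<r$,
\begin{equation}\label{E5.4}
\big(Q(y)-C\omega r^k\norm{Q}\big)_+\leq v(x+y)\leq\big(Q(y)+C\omega r^k\norm{Q}\big)_+ .
\end{equation}

Let $\cP^+$ and $\cP^-$ be the cones of nonnegative and of nonpositive homogeneous polynomials of degree $k$. In the next lemma, $Q$ and $m$ are regarded as functions of $t$.

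\begin{lem}[The flow]\label{L5.3}
In a window of degree $k$,
\begin{equation}\label{E5.5}
\partial_t(mQ)=2\Pi_k(Q_+)+O(\omega\norm{Q}),\qquad\text{that is,}\qquad m\dot Q=2\Pi_k(Q_-)+O(\omega\norm{Q}).
\end{equation}
Let $t\leq t'$ lie in the window. If $k$ is odd, then
\begin{equation}\label{E5.6}
\norm{(\sqrt mQ)(t')-(\sqrt mQ)(t)}\leq Cm(t)^{-1}\norm{(\sqrt mQ)(t)}.
\end{equation}
If $k$ is even, then
\begin{align}
\norm{Q(t')-Q(t)}&\leq C\big(\dist(\hQ(t),\cP^+)+m(t)^{-1}\big)\norm{Q(t)},\label{E5.7}\\
\norm{(mQ)(t')-(mQ)(t)}&\leq C\big(\dist(\hQ(t'),\cP^-)+m(t)^{-1}\big)\norm{(mQ)(t')}.\label{E5.8}
\end{align}
\end{lem}

\begin{proof}
By Proposition~\ref{P2.3}(iii) and \eqref{E5.3}, $\partial_t(mQ)=[\dot K_r*Q_+]^k_0+O(\omega\norm{Q})$. Let $|\alpha|=k$. The integral of $Q_+(z)\,\partial^\alpha K_r(-z)$ over $B_r$ does not depend on $r$, by scaling. Outside $B_r$, the integrand equals $Q_+(z)\,\partial^\alpha K(-z)$, which is homogeneous of degree $-n$. Differentiating the integral over $B_1$ in $t$, we obtain
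$$[\dot K_r*Q_+]^k_0(y)=c_n\int_{\mathbb S^{n-1}}Q_+(z)\,\big[\,|\cdot-z|^{-n}\big]^k_0(y)\dd\mathcal H^{n-1}(z).$$
The Poisson kernel has the expansion $(1-|y|^2)|y-z|^{-n}=\sum_lZ_l(y,z)$, where $Z_l$ is the zonal harmonic of degree $l$ for the normalized measure. So the part of degree $k$ of $|y-z|^{-n}$ is $\sum_{0\leq i\leq k/2}|y|^{2i}Z_{k-2i}(y,z)$. This is the kernel of $\Pi_k$. Since $c_n|\mathbb S^{n-1}|=\dot m=2$ and $Q_+-Q=Q_-$, we get \eqref{E5.5}.

Observe that $\int_t^{t'}\omega/m\leq C/m(t)$. If $k$ is odd, then $|Q|$ is an even function, so $\Pi_k(Q_+)=Q/2$. Then \eqref{E5.5} gives $\partial_t(\sqrt mQ)=O(\omega/m)\norm{\sqrt mQ}$, and \eqref{E5.6} follows from Gronwall's lemma.

Let $k$ be even, and let $R\in\cP^+$. In $L^2(\mathbb S^{n-1})$ we have $(\Pi_kQ_-,Q-R)=(Q_-,Q-R)\leq0$. Hence
$$\partial_t\norm{Q-R}\leq C\frac\omega m\big(\norm{Q-R}+\norm{R}\big).$$
Gronwall's lemma, with $R$ the point of $\cP^+$ nearest to $Q(t)$, gives \eqref{E5.7}. For $R\in\cP^-$ we have instead $(\Pi_kQ_+,mQ-R)\geq0$, and so
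$$\partial_t\norm{mQ-R}\geq-C\frac\omega m\big(\norm{mQ-R}+\norm{R}\big).$$
Integrating backward from $t'$, with $R$ nearest to $(mQ)(t')$, gives \eqref{E5.8}.
\end{proof}

Points at which $\hQ$ stays away from both cones form a small set.

\begin{lem}\label{L5.4}
Let $n\geq2$ and $\epsilon,\nu>0$. There are $r_2>0$ and $C$ with the following property. Let $0<\delta\leq r\leq r_2$, and let $E\subset\cF\cap U$ have diameter at most $r$. Suppose that, at all radii in $(\delta,r)$, every point of $E$ has the same even degree $k$ and satisfies $\dist(\hQ,\cP^+\cup\cP^-)\geq\epsilon$. Then $E$ can be covered by $C(r/\delta)^{n-2+\nu}$ balls of radius $\delta$.
\end{lem}

\begin{proof}
Let $A$ be large and $A\delta\leq\varrho\leq r/A$. At radius $\varrho$, all points of $E$ have $\omega\leq\omega_0:=1/m(r_2)+2/A$. Take $x,x'\in E$ with $|x-x'|\leq\varrho$, and let $Q=P^k_{x,\varrho}$. By \eqref{E5.3} and Proposition~\ref{P2.3}(i), $\varrho|D^{k+1}W_\varrho|\leq C\omega_0\norm{Q}$ in $B_{2\varrho}(x)$. So Taylor's formula gives
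$$P^{k-1}_{x',\varrho}=P^{k-1}_{x,\varrho}+(x'-x)\cdot\nabla Q+O(\omega_0\varrho\norm{Q}),$$
and also $S(x',\varrho)\leq CS(x,\varrho)$. Using \eqref{E5.3} at both points, we obtain
$$\|(x'-x)\cdot\nabla\hQ\|\leq C\omega_0\varrho .$$
If the linear map $e\mapsto e\cdot\nabla\hQ$ has rank at most one, then $\hQ$ is a multiple of the $k$-th power of a linear form, and lies in $\cP^+\cup\cP^-$. By compactness, its second largest singular value is therefore at least $c(\epsilon)>0$. Thus $x'$ lies within $C\omega_0\varrho$ of an $(n-2)$-plane that depends only on $x$ and $\varrho$.

Consequently, if $C\omega_0\leq\lambda<1$, each subset of $E$ of diameter at most $\varrho$ is a union of at most $C_n\lambda^{2-n}$ sets of diameter at most $\lambda\varrho$. Choose $\lambda$ with $C_n\leq\lambda^{-\nu}$. Then choose $A$ and $r_2$ so that $C\omega_0\leq\lambda$. Iterating from $\varrho=r/A$ down to $A\delta$ proves the lemma.
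\end{proof}

We now divide the windows further. Fix a finite set $\mathcal E$ of unit vectors and $c_0>0$ such that every homogeneous polynomial of degree at most $N$ and norm $1$ has absolute value at least $2c_0$ at some point of $\mathcal E$. An interval contained in a window is \emph{rigid} if, for some $e\in\mathcal E$, we have $|\hQ(e)|\geq c_0$ throughout. It is \emph{thin} if the degree is even and $\dist(\hQ,\cP^+\cup\cP^-)\geq\epsilon_0$ throughout. There are no thin intervals when $n=1$.

Take $\epsilon_0$ and $r_1$ small. By \eqref{E5.6}, a window of odd degree is rigid. In a window of even degree, consider the times that come after some time at which $\dist(\hQ,\cP^+)<\epsilon_0$. They form an interval on which $\hQ$ oscillates by at most $C(\epsilon_0+1/m(r_1))$, by \eqref{E5.7}. So this interval is rigid. By \eqref{E5.8}, the same is true of the times that come before some time at which $\dist(\hQ,\cP^-)<\epsilon_0$. What remains of the window is a thin interval. Hence, for each $x\in\cF\cap U$, the range of radii $(0,r_1]$ splits into at most $3N$ intervals, each rigid or thin. We call them the \emph{stages} of $x$.

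Rigid intervals give a cone condition. Let $\pi_e$ be the orthogonal projection onto $e^\perp$, and suppose that $(r_x,r]$ is rigid for $x$ with direction $e$. If $A$ is large and $r_1$ is small, then
\begin{equation}\label{E5.9}
|x'-x|\leq C\big(|\pi_e(x'-x)|+r_x\big)\quad\text{for all }x'\in\cF\text{ with }|x'-x|\leq r/A .
\end{equation}
Indeed, we may assume that $|x'-x|>Ar_x$. At radius $2|x'-x|$ we then have $\omega\leq1/m(r_1)+3/A$. Since $x'\in\cF$, \eqref{E5.4} forces $|\hQ|\leq C\omega\leq c_0/2$ at the unit vector $(x'-x)/|x'-x|$. So this vector is at a fixed distance from $\pm e$.

\begin{prop}\label{P5.5}
Let $0<\delta\leq r\leq r_1$, and let $E\subset\cF\cap U$ have diameter at most $r$. Suppose that each $x\in E$ has at most $i$ stages that meet $[\delta,r]$. Then $E$ can be covered by $C_i(r/\delta)^{n-1}$ balls of radius $\delta$.
\end{prop}

\begin{proof}
We use induction on $i$. For $i=0$ the set is empty. For $x\in E$, call the stage that contains $r$ the top stage of $x$. After splitting $E$ into a bounded number of pieces, we may assume that $\diam E\leq r/A$ and that the top stages all have the same degree. We may also assume that they are all thin, or all rigid with the same direction $e$. Let $r_x$ be the maximum of $\delta$ and the smallest endpoint of the top stage.

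It suffices to cover $E$ by subsets $E_j$, with numbers $\varrho_j\geq\delta$, such that
\begin{equation}\label{E5.10}
\diam E_j\leq C\varrho_j,\qquad r_x\geq\frac{\varrho_j}2\ \text{ for }x\in E_j,\qquad\sum_j\varrho_j^{n-1}\leq Cr^{n-1}.
\end{equation}
Indeed, if $\varrho_j\leq4\delta$, then $E_j$ is covered by $C$ balls of radius $\delta$. Otherwise, for $x\in E_j$, the interval $[\delta,\varrho_j/4]$ misses the top stage. We then cut $E_j$ into $C$ pieces of diameter at most $\varrho_j/4$ and apply the induction hypothesis. In both cases $C(\varrho_j/\delta)^{n-1}$ balls suffice, and we sum over $j$.

\medskip
\noindent\underline{Thin stages:} We may assume that $r_1\leq r_2$, with $r_2$ given by Lemma~\ref{L5.4} for $\epsilon=\epsilon_0$ and $\nu=\frac12$. For each $\varrho=2^l\delta\leq r$, $l\geq0$, the set $\{x\in E:\varrho\leq r_x<2\varrho\}$ is covered by $C(r/\varrho)^{n-3/2}$ balls of radius $\varrho$. We take its intersections with these balls as sets $E_j$, with $\varrho_j=\varrho$. Then \eqref{E5.10} holds, because $\sum_\varrho(r/\varrho)^{n-3/2}\varrho^{n-1}\leq Cr^{n-1}$.

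\medskip
\noindent\underline{Rigid stages:} For $\xi\in\pi_e(E)$, define
$$\varrho(\xi)=\inf_{x\in E}\big(r_x+|\xi-\pi_ex|\big).$$
This function is $1$-Lipschitz and takes values in $[\delta,r]$. By Vitali's lemma there are points $\xi_j\in\pi_e(E)$ such that, with $\varrho_j=\varrho(\xi_j)$, the balls in $e^\perp$ of centre $\xi_j$ and radius $\varrho_j/10$ are disjoint, and those of radius $\varrho_j/2$ cover $\pi_e(E)$. In particular, $\sum\varrho_j^{n-1}\leq Cr^{n-1}$. Let
$$E_j=\{x'\in E:|\pi_ex'-\xi_j|\leq\varrho_j/2\}.$$
For $x'\in E_j$ we have $r_{x'}\geq\varrho(\pi_ex')\geq\varrho_j/2$. Finally, choose $x\in E$ with $r_x+|\xi_j-\pi_ex|\leq2\varrho_j$. By \eqref{E5.9}, every $x'\in E_j$ satisfies $|x'-x|\leq C\varrho_j$. This proves \eqref{E5.10}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
By Proposition~\ref{P5.2} and compactness, it is enough to work in one of the sets $U$. The covering estimate in (a) is Proposition~\ref{P5.5} with $i=3N$.

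For (b), consider the last window of $x$, for which $t_+=\infty$. Let $k$ be its degree and $Q_r=P^k_{x,r}$. For small $r$ we have $\omega\leq C\ell(r)$, so the two-sided bound is \eqref{E5.4}. Recall that $m=2t+\mathrm{const}$. If $k$ is odd, then \eqref{E5.6} shows that $\sqrt mQ$ converges to a nonzero limit. This is case (i).

Let $k$ be even. If $\dist(\hQ(t_j),\cP^+)\to0$ for some sequence $t_j\to\infty$, then \eqref{E5.7} shows that $Q$ converges to a nonzero limit. The limit lies in $\cP^+$, and this is case (ii). Next suppose that $\dist(\hQ(t_j),\cP^-)\to0$. For large $t\leq t'$, we apply \eqref{E5.8} to the pairs $(t,t_j)$ and $(t',t_j)$, and let $j\to\infty$. This gives
$$\norm{(mQ)(t')-(mQ)(t)}\leq Cm(t)^{-1}\norm{(mQ)(t)}.$$
So $mQ$ converges to a nonzero element of $\cP^-$, which is case (iii).

In the remaining case, $\hQ$ eventually stays at a positive distance from $\cP^+\cup\cP^-$. Use the time $\sigma=\log m$, and put $\gamma(\sigma)=\|\hQ_-\|^2$ and $Z=\Pi_k(\hQ_-)+\gamma\hQ$. Then $Z$ is orthogonal to $\hQ$, and \eqref{E5.5} gives
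$$\frac{\dd}{\dd\sigma}\log\norm{Q}=-\gamma+O(\omega),\qquad\frac{\dd\hQ}{\dd\sigma}=Z+O(\omega),\qquad\frac{\dd\gamma}{\dd\sigma}=-2\norm{Z}^2+O(\omega).$$
Since $\omega=O(e^{-\sigma})$, the function $\gamma$ has a limit and $\int^\infty\norm{Z}^2\dd\sigma<\infty$. The limit lies in $(0,1)$, because $\hQ$ stays away from both cones. As $Z$ is Lipschitz in $\sigma$, it tends to $0$. This is case (iv).

The points of type (iv) form a countable union of sets, on each of which the degree $k$ and a lower bound $\epsilon$ for $\dist(\hQ,\cP^+\cup\cP^-)$ are fixed below a fixed radius. By Lemma~\ref{L5.4}, each of these sets has dimension at most $n-2+\nu$ for every $\nu>0$. When $n=1$ there are no such points.

At every other point of $\cF\cap U$, the polynomial $\hQ$ converges. So some interval $(0,r]$ with $r$ rational is rigid, and \eqref{E5.9} holds with $r_x=0$. The points with a given $r$ and a given $e\in\mathcal E$ that lie in a ball of diameter $r/A$ are therefore contained in a Lipschitz graph over $e^\perp$. Thus $\cF$ is covered by countably many Lipschitz graphs, up to a set of $\mathcal H^{n-1}$ measure zero. This completes the proof of (a).
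\end{proof}

\end{document}
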